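# Gaussian mixtures with unbounded means: exponential bounds and the limit law of the likelihood ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximum likelihood for mixtures of $k$ standard Gaussian laws in $\mathbb R^d$ with no bound on the means. We prove an exponential bound for the maximum of the likelihood ratio, uniformly in the true mixture. It shows that the maximum likelihood estimator has squared Hellinger risk of order $(\log\log n)/n$, and we prove that no estimator does better. We then find the null limit law of the likelihood ratio for $k_0$ against $k$ components, for all $k_0<k$ and all $d$. The limit is a sum of the top points of a Poisson process and does not depend on the true mixture. This solves Hartigan's problem in general order and dimension, and it identifies the smallest penalty that selects the order consistently. Finally, if the number of components is unrestricted, the likelihood ratio has exact order $(\log n)^{d/2}$.

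## 1. Introduction

Golubev and Spokoiny (2009) proposed to control the maximum of a contrast $L$ and the loss of its maximizer by a single inequality,
$$
\mathbb E\sup_{\theta}\exp\{\rho[\mu(\theta)L(\theta,\theta_0)+s\,\mathfrak M(\theta,\theta_0)]\}\le C(\rho,s), \tag{1.1}
$$
where $\mathfrak M$ is the rate function. One of their aims was to dispense with compactness of the parameter set. In a change point example their constant grows like $\log n$, and the risk bound acquires a factor $\log\log n$. Two questions arise. Is such a factor a defect of the bound, a defect of the estimator, or a property of the model? And what replaces the Wilks theorem when it appears?

We answer both for the classical non-compact model, the Gaussian location mixture. Let $\varphi$ be the standard normal density on $\mathbb R^d$, $\varphi_\theta=\varphi(\cdot-\theta)$, and $p_G=\int\varphi_\theta\,dG(\theta)$. Let $\mathcal G_k$ be the set of probability measures on $\mathbb R^d$ with at most $k$ atoms, and $\mathcal G_\infty$ the set of all probability measures. We observe an i.i.d. sample $X_1,\dots,X_n$ from $p_0=p_{G_0}$ and put
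$$
L(G)=\sum_{i=1}^n\log\frac{p_G}{p_0}(X_i),\qquad \Lambda_k=\max_{G\in\mathcal G_k}L(G),\qquad H^2(G)=\int(\sqrt{p_G}-\sqrt{p_0})^2 .
$$
Projecting the means on the convex hull of the sample does not decrease $L$. So there is a maximizer $\widetilde G_k$ carried by this hull; see Lindsay (1983) for $k=\infty$.

Hartigan (1985) discovered that the likelihood ratio for one against two components on the line diverges, and he conjectured the rate $\log\log n$. Bickel and Chernoff (1993) found a Gumbel limit for the score process, and Liu and Shao (2004) proved it for the likelihood ratio. See also Hall and Stewart (2005) and Azaïs, Gassiat and Mercadier (2006). To our knowledge, these results have not been extended to general order and dimension. The general theory confines the means to a compact or slowly growing set: see Dacunha-Castelle and Gassiat (1999), Keribin (2000), Liu and Shao (2003), and Gassiat and van Handel (2013). On a compact set the limit depends on that set and on $G_0$. For $k=\infty$, $d=1$ and $G_0=\delta_0$, Jiang and Zhang (2019) obtained a lower bound of order $\sqrt{\log n}$ and, under a restriction on the support, an upper bound of order $\log n$.

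A second line of work concerns the Hellinger risk. With bounded means and fixed $k,d$, its minimax order is $1/n$ (Doss, Wu, Yang and Zhou, 2023). Without such a bound, the general results that we know lose at least a factor $\log n$; see Baraud, Birgé and Sart (2017) and Saha and Guntuboyina (2020). Iterated logarithms also occur in the worst-case likelihood ratio of logistic regression (Chardon, Pathak and Zhivotovskiy, 2026).

### 1.1. An example: one additional component

Let $p_0=\varphi$ and add a small component at $\theta$. Its score is $\varphi_\theta/\varphi-1$, and
$$
\varphi_\theta(x)/\sqrt{\varphi(x)}=e^{|\theta|^2/2}\sqrt{\varphi(x-2\theta)} . \tag{1.2}
$$
Thus the component is detected by the observations near $2\theta$. Such observations are plentiful as long as $|\theta|$ stays below
$$
R=\sqrt{(\log n)/2}.
$$
In this ball the normalized scores resemble a stationary Gaussian field with covariance $e^{-|\theta-\theta'|^2/2}$. The best component should therefore gain about $\log R^d$. This is the picture of Hartigan and of Bickel and Chernoff.

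Three things must be added to prove it in general. The singular part of the model near the true atoms has to be separated from the remote components. Several remote components may interact. Finally, the shell $R<|\theta|<2R$ is larger than the ball and the scores there are not Gaussian, so it has to be shown to contribute less.

### 1.2. Main result

Let $\omega_d$ be the volume of the unit ball, and set
$$
b_n=d\log\log n+(d-1)\log(d\log\log n)+2\log\omega_d-d\log2-(d+1)\log(2\pi).
$$
Let $\Gamma_1<\Gamma_2<\dots$ be the points of a unit rate Poisson process on $(0,\infty)$. If $G_0$ has exactly $k_0$ atoms, we prove that for every $k>k_0$
$$
2(\Lambda_k-\Lambda_{k_0})-(k-k_0)\,b_n\ \xrightarrow{\ d\ }\ -2\sum_{j=1}^{k-k_0}\log\Gamma_j .
$$
For $d=1$ we have $b_n=\log\log n-\log(2\pi^2)$, the centering of Liu and Shao. The proof starts from a bound of type (1.1), which holds uniformly in $G_0$ with right-hand side $(\log n)^C$.

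Section 2 states the theorems and their consequences. Section 3 contains the proofs.

## 2. Bounds and limit laws for the maximum likelihood ratio

### 2.1. The exponential bound

For the likelihood contrast and $\mu=1/2$, the rate function is $-n\log(1-H^2/2)$. It is of order $nH^2$ when $H\le1$.

**Theorem 2.1.** *There are $c,C>0$, depending only on $k$ and $d$, such that for all $n\ge16$ and all $G_0\in\mathcal G_k$*
$$
\mathbb E\sup_{G\in\mathcal G_k}\exp\Big\{c\Big[L(G)+\frac{n}{32}H^2(G)\Big]\Big\}\le(\log n)^C .
$$

No condition is imposed on the size of the means, their separation, or the weights. The next result shows that the resulting iterated logarithm belongs to the model.

**Theorem 2.2.** *Let $k\ge2$. There are $c,C>0$, depending only on $k$ and $d$, such that for all large $n$*
$$
c\,\frac{\log\log n}{n}\le\inf_{\widehat p}\sup_{G_0\in\mathcal G_k}\mathbb E\int(\sqrt{\widehat p}-\sqrt{p_0})^2\le\sup_{G_0\in\mathcal G_k}\mathbb E\,H^2(\widetilde G_k)\le C\,\frac{\log\log n}{n}.
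$$

### 2.2. The limit law

From now on, except in Sections 3.1 and 3.2, $G_0=\sum_{j\le k_0}\pi_j\delta_{a_j}$ is fixed, with distinct $a_j$ and positive $\pi_j$.

**Theorem 2.3.** *For every fixed $q\ge1$,*
$$
\big(2(\Lambda_{k_0+j}-\Lambda_{k_0+j-1})-b_n\big)_{j\le q}\ \xrightarrow{\ d\ }\ (-2\log\Gamma_j)_{j\le q}.
$$

**Theorem 2.4.** *We have $\Lambda_\infty=O_P((\log n)^{d/2})$. Moreover, $\mathbb P(\Lambda_\infty\ge c(\log n)^{d/2})\to1$ for some $c>0$.*

For $d=1$, Theorem 2.4 shows that the lower bound of Jiang and Zhang is the true order, with no restriction on the support.

**Remark 2.1.** The covariance of the components is known throughout, and we do not track the dependence of constants on $k$ and $d$. Theorem 2.3 is not claimed uniformly in $G_0$. As is usual for extremes, its convergence should be expected to be slow.

### 2.3. Some corollaries

#### 2.3.1. Confidence sets and tests

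By Theorem 2.1 and Markov's inequality, the set
$$
\{G\in\mathcal G_k:\ \Lambda_k-L(G)\le C[\log\log n+\log(1/\alpha)]\}
$$
covers every $G_0\in\mathcal G_k$ with probability at least $1-\alpha$. By Theorem 2.3, the test of $k_0$ against $k_0+1$ components is asymptotically pivotal:
$$
\mathbb P\big(2(\Lambda_{k_0+1}-\Lambda_{k_0})\le b_n+x\big)\to\exp(-e^{-x/2}).
$$

#### 2.3.2. The minimal penalty

**Corollary 2.5.** *Fix $K>k_0$ and let $0\le\mathrm{pen}_n=o(n)$. Let $\widehat k$ maximize $\Lambda_k-k\,\mathrm{pen}_n$ over $k\le K$. Then $\mathbb P(\widehat k=k_0)\to1$ if and only if $2\,\mathrm{pen}_n-b_n\to\infty$. In particular, BIC is consistent without a bound on the means.*

*Proof.* By Lemma 3.1 below, $H\ge c$ on $\mathcal G_{k_0-1}$. Theorem 2.1 then gives $\Lambda_{k_0-1}\le-c'n$ with probability tending to one, whereas $\Lambda_{k_0}\ge0$. So the order is not underestimated. By Theorem 2.3, the probability that some $k>k_0$ beats $k_0$ tends to zero exactly when $2\,\mathrm{pen}_n-b_n\to\infty$. □

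## 3. Proofs

Write $P_0$ for the law of $X_1$, $P_n$ for the empirical measure, and $\nu_n=\sqrt n(P_n-P_0)$. Auxiliary facts and quoted results are collected in Section 3.6.

### 3.1. Proof of Theorem 2.1

It suffices to show that
$$
\mathbb P\big(\sup\nolimits_G[L(G)+nH^2(G)/32]>x\big)\le Ce^{-cx},\qquad x\ge C\log\log n .
$$
We have $L(G)\le\sum_i\log\{\varphi(0)/p_0(X_i)\}$, $\int\sqrt{p_0}\le C$ and $H^2\le2$. Markov's inequality therefore settles the case $x\ge Cn$. By monotonicity in $x$, we may assume $x\le n$.

The idea is that a Hellinger ball has an envelope only logarithmically larger than its radius. The use of local envelopes for VC classes goes back to Alexander; see Giné and Koltchinskii (2006).

*Step 1: truncation.* Put $T^2=C_1(x+\log n)$ with $C_1$ large. Let $\mathcal X$ be the union of the cubes $Q$ of the lattice $T^{-1}\mathbb Z^d$ that come within distance $T$ of an atom of $G_0$. There are $M\le CT^{2d}$ such cubes, and $nP_0(\mathcal X^c)\le e^{-x}$.

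Collapse $\mathcal X^c$ to one point, regarded as an additional cell $Q$ with $|Q|=1$. This does not change $L$ if all observations lie in $\mathcal X$. The Hellinger distance $H_*$ of the collapsed model satisfies $H^2\le2H_*^2+3P_0(\mathcal X^c)$.

*Step 2: local brackets.* Let $1/n\le\sigma^2\le16$, and let $\mathcal P(\sigma)$ be the set of collapsed densities $p=p_G$ with $H_*\le\sigma$. We claim that its Hellinger bracketing numbers satisfy
$$
\log N(\delta)\le C\log(2T\sigma/\delta),\qquad c_*\sigma^2\le\delta\le\sigma, \tag{3.1}
$$
where $c_*$ is the constant of Lemma 3.9.

For a cube $Q$ with center $x_Q$, let $p^Q$ be the part of $p$ that comes from means within distance $T$ of $x_Q$. On $Q$ we have $0\le p-p^Q\le e^{-T^2/4}$. In the variable $T(x-x_Q)$, the function $p^Q/\varphi_{x_Q}$ is a sum of at most $k$ exponentials with exponents of norm at most one. So Lemma 3.8 applies to differences of two such functions.

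By Cauchy–Schwarz, $\int_Q|p-p_0|\le2\sigma\sqrt{P_0(Q)}+\sigma^2$. Lemma 3.8 gives
$$
\sup_Q|p-p_0|\le e_Q:=C\big(\sigma\sqrt{P_0(Q)}+\sigma^2\big)/|Q| .
$$

Put $\eta=c\delta^2/(M\sigma^2)$. For large $C_1$ we have $e^{-T^2/4}\le\eta\sigma^2$. Classify the densities by the integer parts of $(p-p_0)/(\eta e_Q)$ at the nodes of Lemma 3.8 in all cubes, and at the collapsed point.

The subgraphs of the functions $p_G$, $G\in\mathcal G_k$, form a VC class of dimension depending only on $k,d$ (Karpinski and Macintyre, 1997). By Sauer's lemma there are at most $(CM/\eta)^C$ classes. By Lemma 3.8, two members of one class differ by at most $C\eta e_Q$ on $Q$. So a class containing $p$ lies in the bracket $[(p-C\eta e_Q)_+,\,p+C\eta e_Q]$.

We bound the contribution of $Q$ to the squared width of this bracket.

- Suppose $P_0(Q)\ge C_2\sigma^2$ with $C_2$ large. Since $p_0^Q$ varies on $Q$ by a bounded factor, the lower function of the bracket is at least $cP_0(Q)/|Q|$. The contribution is at most $C\eta^2e_Q^2|Q|^2/P_0(Q)\le C\eta\sigma^2$.
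- Otherwise the contribution is at most $C\eta e_Q|Q|\le C\eta\sigma^2$.

The total is at most $CM\eta\sigma^2\le\delta^2$, which proves (3.1).

*Step 3: peeling.* Let $g_p=\log\{(p+p_0)/(2p_0)\}$. Concavity gives $L\le2nP_ng_p$. Also $P_0g_p\le-\int(\sqrt{(p+p_0)/2}-\sqrt{p_0})^2\le-H_*^2/16$. Hence
$$
L\le2\sqrt n\,\nu_ng_p-nH_*^2/8 .
$$
Take $\sigma_j=2^j\sqrt{x/n}$ for $j\ge0$, until $\sigma_j\ge\sqrt2$. The entropy integral for $\mathcal P(\sigma_j)$ is at most $C\sigma_j\sqrt{\log T}$, and $x\ge C'\log T$ with $C'$ as large as we wish.

By Lemma 3.9, outside an event of probability $Ce^{-cx}$ we have $\sqrt n\,\nu_ng_p\le n\sigma_j^2/128$ on $\mathcal P(\sigma_j)$ for all $j$. Then $L+nH_*^2/16\le x/64$ for all $G$. Step 1 completes the proof. □

### 3.2. Proof of Theorem 2.2

The upper bound follows from Theorem 2.1, Jensen's inequality and $L(\widetilde G_k)\ge0$.

For the lower bound, let $M=\lfloor(\log n)^{1/4}\rfloor$ and $n\varepsilon^2=(\log M)/4$. Fix a vector $e$ of large norm. For $1\le j\le M$ put
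$$
\theta_j=je,\qquad \mu_j=\varepsilon e^{-|\theta_j|^2/2},\qquad p_j=(1-\mu_j)\varphi+\mu_j\varphi_{\theta_j}.
$$
By (1.2), $(p_j-\varphi)/\sqrt\varphi=\varepsilon\sqrt{\varphi_{2\theta_j}}-\mu_j\sqrt\varphi$. In particular, the Kullback–Leibler divergence of $p_j$ from $\varphi$ is at most $\varepsilon^2$.

On the unit ball around $2\theta_j$ we have, for $l\ne j$ and large $n$, both $p_j-p_l\ge c\varepsilon\sqrt\varphi$ and $p_j,p_l\le2\varphi$. So the squared Hellinger distances between the $p_j$ are at least $c\varepsilon^2$. Fano's lemma gives the claim. □

### 3.3. Separating the remote components

Constants may now depend on $G_0$. Put $\ell=\log R$ and $a=\max_j|a_j|$, and note that $n=e^{2R^2}$. A quantity is *negligible* if it is $O(R^{-\tau})$, or $O_P(R^{-\tau})$, for every $\tau$. With probability tending to one, all observations and all atoms of $\widetilde G_k$ lie in
$$
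B=\{|x|\le2R+a+1\}.
$$
We work on this event.

Write $p_0=\varphi e^b$. The function $b$ is convex and $a$-Lipschitz. Let $\|\cdot\|$ be the norm of $L^2(P_0)$, and put
$$
\psi_\theta=\frac{\varphi_\theta/p_0}{\|\varphi_\theta/p_0\|},\qquad Z_n(\theta)=\nu_n\psi_\theta .
$$
The probability density $\psi_\theta^2p_0$ is proportional to $\exp\{-|x-2\theta|^2/2-b(x)\}$. Hence
$$
\psi_\theta^2(x)\,p_0(x)=\exp\{-|x-2\theta|^2/2+O(1+|x-2\theta|)\}. \tag{3.2}
$$
The derivatives of the logarithm of the normalizing constant are multiples of the cumulants of this density. So every $\theta$-derivative of $\psi_\theta$ equals $\psi_\theta$ times a polynomial in $x-2\theta$ with bounded coefficients. By Lemma 3.7,
$$
\mathbb E\sup_{|\theta|\le r}\big(Z_n^2+|\nabla Z_n|^2\big)\le Cr^d,\qquad r\ge1. \tag{3.3}
$$

For $t=p_\Pi/p_0$, where $\Pi$ is a finite measure, define
$$
W(t)=\sum_i\log(1+t(X_i))-nP_0t,\qquad v(t)=P_0\min(t,t^2).
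$$
Then
$$
W(t+t')\le W(t)+W(t'),\qquad \mathbb Ee^{W(t)}\le1,\qquad W(t)=\sqrt n\,\nu_n\log(1+t)-n\kappa(t), \tag{3.4}
$$
where $\kappa(t)=P_0[t-\log(1+t)]$ lies between $v(t)/4$ and $v(t)$.

Fix disjoint small balls $U_j$ around the $a_j$. Let $U$ be their union and $G^U$ the restriction of $G$ to $U$. Set
$$
N(G)=G(U^c)+\sum_j\Big\{|G(U_j)-\pi_j|+\Big|\int_{U_j}(\theta-a_j)\,dG\Big|+\int_{U_j}|\theta-a_j|^2dG\Big\}.
$$
For bounded means, an inequality like the first one below is due to Gassiat and van Handel (2014).

**Lemma 3.1.** *For every $G\in\mathcal G_\infty$ we have $N(G)\le CH(G)$ and*
$$
|p_{G^U}/p_0-1|\le CN(G)e^{C|x|}. \tag{3.5}
$$
*Moreover, $v(p_\Pi/p_0)\le CH^2(G)$ for every measure $\Pi\le G-G^U$.*

*Proof.* If $F=f*\varphi$ with $f$ bounded, then $|\int F\,d(G-G_0)|\le2H(G)\sup|f|$. Constants have this form, and so do polynomials multiplied by Gaussian functions of variance at least two.

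The choice $F=\prod_j(1-e^{-|\theta-a_j|^2/(4k_0)})$ bounds $G(U^c)$ and the second moments in $N(G)$. For the remaining terms take $F$ to be a polynomial times $e^{-|\theta|^2/4}$, with prescribed values and gradients at the $a_j$, and use Taylor's formula.

Taylor's formula also gives
$$
\Big|\int F\,d(G^U-G_0)\Big|\le CN(G)\|F\|_{C^2(U)} \tag{3.6}
$$
for smooth $F$, and (3.5) is a special case.

Finally, $p_\Pi/p_0\le(p_G/p_0-1)_++CH(G)e^{C|x|}$. The value of $v$ at each of these two summands is at most $CH^2(G)$. □

Let $D_n\to\infty$ with $D_n\le(\log n)^{d+2}$, and put $\sigma^2=D_n/n$ and $A=\log D_n$.

**Lemma 3.2.** *Let $G=(1-m)G'+\Pi$, where $G'$ is a probability measure on $\{|\theta|<A\}$ and $\Pi$ is a measure of mass $m$ on $B\cap\{|\theta|\ge A\}$. Put $t=p_\Pi/p_0$. The following hold uniformly in $G$.*

1. *If $H(G)\le\sigma$, then $L(G)\le L(G')+W(t)+o_P(1)$ and $L(G')\le O_P(A^{2d})$.*
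2. *If $G'$ is carried by $U$, $H(G')\le\sigma$ and $v(t)\le\sigma^2$, then $L(G)\ge L(G')+W(t)-o_P(1)$.*

*Proof.* In both cases $v(t)\le C\sigma^2$. Let $\mu$ be the mass of $\Pi$ in a unit cube with center $\theta$. Integration over the unit ball around $\theta$ gives $v(t)\ge c\min(\mu,\mu^2e^{|\theta|^2/3})$. On $B$ we have $e^{-|\theta|^2/6}\ge n^{-1/3-o(1)}\ge\sigma$, so $\mu\le C\sigma e^{-|\theta|^2/6}$. Summing over the cubes,
$$
t(x)p_0(x)\le C\sigma e^{-c(A^2+|x|^2)},\qquad nm^2\le CD_ne^{-cA^2}\to0 . \tag{3.7}
$$
With $\varrho=(1-m)p_{G'}/p_0$,
$$
L(G)=L(G')+n\log(1-m)+\sum_i\log(1+t/\varrho)(X_i).
$$
Let $\epsilon(x)=C\sigma e^{C|x|}$, which is $o(1)$ on $B$. By (3.5), $\varrho\ge1-\epsilon$ in case 1 and $\varrho\le1+\epsilon$ in case 2. Replacing $\varrho$ by one therefore costs at most $2\sum_i(t\epsilon)(X_i)$ in the required direction. By (3.7), this sum has a majorant that does not depend on $G$ and has expectation at most $CD_ne^{-cA^2}\to0$. This proves both inequalities for $L(G)$.

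It remains to bound $L(G')$ in case 1. Put $h=H(G')$ and $f=p_{G'}/p_0-1$. Then $N(G')\le C\min(h,\sigma)$, so $|f|\le C\sigma e^{CA(1+|x|)}\le1/2$ on $B$. Consequently
$$
L(G')\le\sqrt n\,\nu_nf-nP_nf^2/4 .
$$

Write $\nu_nf^2$ as a double integral against $G'-G_0$. Applying (3.6) in each variable, together with $G'(U^c)\le N(G')$ and Lemma 3.7, gives $|\nu_nf^2|\le h^2O_P(e^{CA^2})$. Since $\|f\|\ge h$ and $e^{CA^2}=n^{o(1)}$, we get $P_nf^2\ge h^2/2$ with probability tending to one.

Let $t^\circ$ be the part of $p_{G'}/p_0$ that comes from $U^c$. By Lemma 3.1,
$$
\|t^\circ\|^2\le v(t^\circ)+P_0(t^\circ)^3\le Ch^2+N(G')^3e^{CA^2}\le Ch^2 .
$$
The $\psi_\theta$ are positive, and by (3.2) their inner products are bounded below when the two parameters lie in one unit cube. Cauchy–Schwarz over the cubes gives $\int_{U^c}\|\varphi_\theta/p_0\|\,dG'\le CA^{d/2}h$. With (3.3) and (3.6) we obtain $|\nu_nf|\le h\,O_P(A^d)$. Thus $L(G')\le\sqrt n\,h\,O_P(A^d)-nh^2/8\le O_P(A^{2d})$. □

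For a single component write $t_{\theta,\alpha}=e^\alpha\varphi_\theta/p_0$. We regard $W$ and $v$ as functions of $(\theta,\alpha)$, and note that $1\le\partial_\alpha\log v\le2$. Put $w=p_0\min(t,t^2)$ and let $P_w$ be the law with density $w/v$. Write $\theta=ru$ with $|u|=1$, and $x=yu+z$ with $z\perp u$. Call $\theta$ *intermediate* if
$$
R+R^{3/4}\le r\le2R-R^{3/4}.
$$

The next lemma says that $P_w$ lives in a ball of bounded radius. For intermediate $\theta$ it lives in a thin slab of this ball.

**Lemma 3.3.** *There is $y_*$ with $|y_*|\le2r+a$ such that, for every $\tau$,*
$$
P_w\exp\{\tau|y-y_*|+\tau|z|\}\le C_\tau .
$$
*If $\theta$ is intermediate and $|\log(nv)|=O(\ell)$, then for large $n$ also*
$$
P_w\exp\{R^{3/4}|y-y_*|/4+\tau|z|\}\le C_\tau .
$$

*Proof.* We have $w=\min(e^\alpha\varphi_\theta,\,e^{2\alpha}\varphi_\theta^2/p_0)$. Since $b$ is Lipschitz,
$$
w(yu+z)=w(yu)\exp\{-|z|^2/2+O(|z|)\}.
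$$
So it suffices to study the density proportional to $w(yu)$. Its logarithmic derivative is $r-y$ where $t>1$, and $2r-y-\partial_ub$ where $t<1$. Thus its mode $y_*$ satisfies $|y_*|\le2r+a$. Since $b$ is convex, $\log w(yu)+y^2/2$ is concave. Hence $|y-y_*|$ is stochastically smaller than the absolute value of a standard normal variable. This proves the first claim.

For intermediate $\theta$, let $y_0$ be the unique root of $t(y_0u)=1$. Then
$$
t(x)=\exp\{r(y-y_0)-b(x)+b(y_0u)\}.
$$
On the unit ball around $(\max(y_0,0)+2)u$ we have $t\ge1$. So $P_0$ gives this ball mass at most $v=e^{-2R^2+O(\ell)}$, which forces $y_0\ge2R-C$. On the other hand,
$$
v\le P_0t^2\le\exp\{2r^2-2ry_0+C(R+y_0)\}.
$$
This forces $y_0\le r+R^2/r+C\le r+R+C$.

The logarithmic derivative is therefore at most $-R^{3/4}+C$ to the right of $y_0$, and at least $R^{3/4}-C$ to its left. So $y_*=y_0$, and $|y-y_*|$ is stochastically smaller than an exponential variable of rate $R^{3/4}/2$. □

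### 3.4. Proof of Theorem 2.3

Let $V_j$ be the Voronoi cell of $a_j$. Define
$$
\Theta_j=\{\theta:\ R^{1/2}\le|\theta|\le R-R^{3/4},\ \text{the ball of radius }R^{1/2}\text{ around }2\theta\text{ lies in }V_j\}.
$$
Put $\Theta=\bigcup_j\Theta_j$, let $s(\theta)=\theta-a_j/2$ on $\Theta_j$, and let $S=s(\Theta)$. For large $n$ the map $s$ is injective.

The points of $B\setminus\Theta$ that are not intermediate lie within $O(R^{3/4})$ of the spheres of radii $R$ and $2R$, or within $O(R^{1/2})$ of the origin or of finitely many hyperplanes. The unit neighborhood of this set has volume $O(R^{d-1/4})$.

We first show that components outside $\Theta$ gain too little.

**Lemma 3.4.** *With probability tending to one,*
$$
\sup\{W(\theta,\alpha):\ \theta\in B\setminus\Theta,\ nv(\theta,\alpha)\le\ell^2\}\le(d-1/8)\,\ell .
$$

*Proof. Step 1: a fine net.* For $|\theta|\le3R$, Lemma 3.3 gives $|\nabla\log v|\le CR$ and $|\nabla\kappa|\le CRv$. A derivative of $\log(1+t)$ of order $j\ge1$ in $(\theta,\alpha)$ is at most $C\min(1,t)(R+|x|)^j$ in absolute value. Its second moment is therefore at most $CR^{2j}v$. The same bound holds for $j=0$.

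Cover the region $\{|\theta|\le3R,\ nv\le R\}$ by cubes of side $1/R$. On each cube $v$ varies by a bounded factor, and at most $R^C$ cubes meet a given dyadic range of $v$. Apply Lemma 3.7 on each cube, and then Markov's inequality to the sum over all cubes, with weights $(nv)^{-1/2}$. With probability tending to one, throughout the region,
$$
|W|+|\nabla W|\le R^{C_1}(nv)^{1/4}.
$$
So the points with $nv\le R^{-4C_1}$ have $W\le1$. Up to an error of one, the remaining points in the supremum may be replaced by a deterministic subset $\mathcal N$ of at most $R^{C_2}$ points.

*Step 2: a coarse net.* Let $\eta=1/(12(d+2))$. There is a set $\mathcal D$ of at most $CR^{d-1/4+d\eta}$ points with the following property. Every $\theta=ru\in B\setminus\Theta$ has some $\theta'\in\mathcal D$ for which $\beta=\theta-\theta'$ satisfies:

- $|\beta|\le R^{-\eta}$, if $\theta$ is not intermediate;
- $|\beta\cdot u|\le R^{1/2}$ and $|\beta-(\beta\cdot u)u|\le R^{-\eta}$, if $\theta$ is intermediate.

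In the first case use the volume bound above. In the second use a polar grid, which needs only $CR^{(d-1)(1+\eta)+1/2}$ points.

Let $(\theta,\alpha)\in\mathcal N$, $t=t_{\theta,\alpha}$ and $t'=t_{\theta',\alpha'}$. The function $\lambda=\log(t'/t)$ is affine, with gradient $-\beta$. Choose $\alpha'\in R^{-\eta}\mathbb Z$ so that $|\lambda(y_*u)|\le R^{-\eta}$. By Lemma 3.3, for every fixed $\tau$,
$$
\int w\,|\lambda|\,e^{\tau|\lambda|}\le C_\tau R^{-\eta}v(t). \tag{3.8}
$$
In particular $v(t')$ is within a factor two of $v(t)$. For each $\theta'$ this leaves $O(\ell R^\eta)$ possible values of $\alpha'$. So there are at most $R^{d-1/6}$ different functions $t'$. By (3.4), with probability tending to one all of them satisfy $W(t')\le(d-1/7)\ell$.

*Step 3: comparison.* Let $\Delta=\log(1+t)-\log(1+t')$. Then $|\Delta|\le|\lambda|$ and $|\Delta|\le|\lambda|e^{|\lambda|}\min(1,t)$. By (3.8) and $nv\le\ell^2$,
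$$
n|\kappa(t)-\kappa(t')|\le n\int w|\lambda|e^{2|\lambda|}=o(1),
$$
and for fixed $\tau$,
$$
\log\mathbb E\exp\{\tau\sqrt n\,\nu_n\Delta\}\le n\tau^2P_0\big[\Delta^2e^{\tau|\Delta|}\big]=o(1).
$$
Hence $\mathbb P(W(t)-W(t')>\ell/100)\le2R^{-\tau/100}$. Take $\tau=100(C_2+1)$ and sum over $\mathcal N$. Since $1/7-1/100>1/8$, the lemma follows. □

Let $\mathfrak W$ be white noise on $\mathbb R^d$ and put $\xi(s)=\mathfrak W(\sqrt{\varphi_{2s}})$. This is a smooth stationary Gaussian field with covariance $e^{-|s-s'|^2/2}$.

**Lemma 3.5.** *The sample and $\xi$ can be coupled so that, uniformly in $\theta,\theta'\in\Theta$,*
$$
Z_n(\theta)=\xi(s(\theta))+O_P(1/R),\qquad P_n(\psi_\theta\psi_{\theta'})=e^{-|s(\theta)-s(\theta')|^2/2}+\text{negligible}.
$$
*For fixed $q$, uniformly in $\theta_l\in\Theta$ and $0\le c_l\le2\ell$, and with $s_l=s(\theta_l)$,*
$$
W\Big(n^{-1/2}\sum_{l\le q}c_l\psi_{\theta_l}\Big)=\sum_lc_l\,\xi(s_l)-\frac12\sum_{l,l'}c_lc_{l'}e^{-|s_l-s_{l'}|^2/2}+o_P(1). \tag{3.9}
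$$
*If $\theta\in\Theta$ and $nv(c\psi_\theta/\sqrt n)\le\ell^2$, then $c\le2\ell$.*

*Proof.* Let $|\theta|\le R-R^{3/4}+O(1)$. By (3.2), $\|\psi_\theta1_{B^c}\|$ is negligible, and on $B$
$$
\psi_\theta^2/n\le\exp\{-2(R-|\theta|)^2+O(R)\}\le e^{-R^{3/2}}. \tag{3.10}
$$
These two facts give the last assertion, because $v$ increases with $c$. They also show that $(P_n-P_0)(\psi_\theta\psi_{\theta'}1_B)$ and its derivatives have negligible variance. By Lemma 3.7, $P_n(\psi_\theta\psi_{\theta'})-P_0(\psi_\theta\psi_{\theta'})$ is uniformly negligible.

For $\theta\in\Theta_j$ and $|x-2\theta|\le R^{1/2}/2$ we have $p_0(x)=\pi_j\varphi_{a_j}(x)(1+O(e^{-c\sqrt R}))$. Together with (3.2), this shows that
$$
\psi_\theta\sqrt{p_0}-\sqrt{\varphi_{2s(\theta)}}\quad\text{is negligible in }L^2(dx). \tag{3.11}
$$
The formula for $P_n(\psi_\theta\psi_{\theta'})$ follows.

Take an $R^{-d-1}$-net of $\Theta$ with at most $R^C$ points. Apply Yurinskii's coupling to the vector of the $\nu_n(\psi_\theta1_B)$ on this net. By (3.10), the error is negligible. The Gaussian vector can be realized as
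$$
\mathfrak W(\psi_\theta1_B\sqrt{p_0})-P_0(\psi_\theta1_B)\,\mathfrak W(\sqrt{p_0}).
$$
Here $P_0\psi_\theta=1/\|\varphi_\theta/p_0\|\le e^{-c|\theta|^2}$ is negligible. By (3.11), $Z_n-\xi\circ s$ is negligible on the net. Both fields have Lipschitz constants $O_P(R^{d/2})$, by (3.3) and Lemma 3.7. This gives the first formula.

Finally, (3.9) follows from (3.10) and $\log(1+t)=t-t^2/2+O(t^3)$. □

Let $Y_1\ge Y_2\ge\dots$ be the ordered maxima of $\xi$ over the closed unit lattice cubes contained in $S$.

**Lemma 3.6.** *The finite-dimensional laws of $(Y_j^2-b_n)_j$ converge to those of $(-2\log\Gamma_j)_j$. For every fixed $x$, the following holds with probability tending to one. Every point of $S$ where $\xi>\sqrt{b_n+x}$ lies in one of these cubes. Any two such points either lie in the same cube at distance less than $1/2$, or are at distance at least $\ell$.*

*Proof.* There are $(1+o(1))\omega_dR^d$ cubes in $S$, and $o(R^d)$ other cubes meet $S$. Put $\mathfrak z=\sqrt{b_n+x}$, so that $\mathfrak z^2\sim2d\ell$. By (3.12) below and the definition of $b_n$, the field exceeds $\mathfrak z$ in a given cube with probability
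$$
(1+o(1))\,e^{-x/2}/(\omega_dR^d).
$$
Applying (3.12) to the union of two touching cubes shows that it exceeds $\mathfrak z$ in both with probability $o(R^{-d})$.

If $|s-s'|\ge1/2$, then $\xi(s)+\xi(s')$ has variance at most $2(1+e^{-1/8})$. By the Borell–TIS inequality, two given cubes, equal or not, contain such a pair of exceedances with probability at most
$$
\exp\{-(2\mathfrak z-C)^2/(4(1+e^{-1/8}))\}\le R^{-1.05d}.
$$
There are $O(R^d\ell^d)$ pairs of cubes within distance $2\ell$. This proves the assertions about locations. It also shows that the expected number of pairs of distinct cubes within distance $2\ell$, both containing exceedances, tends to zero.

Multiply the kernel $\sqrt\varphi$ in the definition of $\xi$ by a smooth cutoff at radius $\ell$. The new field is independent at distances greater than $\ell$. By Lemma 3.7, it differs from $\xi$ by more than $1/R$ on $B$ with negligible probability. So the preceding estimates hold for it too. The Chen–Stein theorem, applied to the events that a cube maximum falls in one of finitely many level intervals, gives a Poisson limit with mean $e^{-x/2}$ above $x$. Its points are $-2\log\Gamma_j$. □

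We can now finish. Fix $k=k_0+q$ and take $D_n=\ell^{3/2}$. By Theorem 2.1, $H(\widetilde G_k)\le\sigma$ and $H(\widetilde G_{k_0})\le\sigma$ with probability tending to one. By Lemma 3.1, both measures then have an atom in every $U_j$. In particular $\widetilde G_{k_0}$ is carried by $U$.

*Lower bound.* Add to $\widetilde G_{k_0}$ the components that correspond to the $q$ highest cube maxima, with $c_l=Y_l$. Their locations are at mutual distance at least $\ell$, and $nv(t)=O_P(\ell)$. Lemma 3.2(2) and (3.9) give
$$
\Lambda_k\ge\Lambda_{k_0}+\tfrac12\sum_{l\le q}Y_l^2-o_P(1).
$$
Note that $\Lambda_{k_0}\ge0$ and $Y_l^2/2=(1+o_P(1))\,d\ell$.

*Upper bound.* Apply Lemma 3.2(1) to $\widetilde G_k$. It gives $L(G')\le o_P(\ell)$. There are at most $q$ atoms with $|\theta_l|\ge A$, and by Lemma 3.1 their contributions $t_l$ satisfy $nv(t_l)\le\ell^2$. If $\theta_l\in\Theta$, then $W(t_l)\le\xi(s_l)_+^2/2+o_P(1)$ by (3.9). Otherwise $W(t_l)\le(d-1/8)\ell$ by Lemma 3.4.

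Now use the subadditivity of $W$ and compare with the lower bound. With probability tending to one, there are exactly $q$ remote atoms and all lie in $\Theta$. Then $G'\in\mathcal G_{k_0}$, so $L(G')\le\Lambda_{k_0}$. The same comparison now shows that $\xi(s_l)_+^2\ge b_n-O_P(1)$ for every $l$.

If $|s_l-s_{l'}|<1/2$ for two of the atoms, then (3.9) gives
$$
W(t_l+t_{l'})\le e^{1/8}Y_1^2/2+o_P(1).
$$
Since $e^{1/8}<2$, this contradicts the lower bound. By Lemma 3.6, the $s_l$ therefore lie in distinct cubes, and we conclude that
$$
2(\Lambda_{k_0+q}-\Lambda_{k_0})=\sum_{l\le q}Y_l^2+o_P(1).
$$
This holds for every fixed $q$ with the same field $\xi$. Lemma 3.6 completes the proof. □

### 3.5. Proof of Theorem 2.4

*Upper bound.* For compactly supported $G_0$, Saha and Guntuboyina (2020) proved $\mathbb EH^2(\widetilde G_\infty)\le C(\log n)^{d+1}/n$. So Lemma 3.2(1) applies with $D_n=(\log n)^{d+2}$.

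Partition $\mathbb R^d$ into cubes of a small fixed side $\eta$. Let $W_Q\ge0$ be the supremum of $W(p_\Pi/p_0)$ over finite measures $\Pi$ on $Q$. By subadditivity,
$$
\Lambda_\infty\le O_P(A^{2d})+\sum_{Q\cap B\neq\emptyset}W_Q .
$$
There are $O(R^d)$ terms, so it suffices to prove $\mathbb EW_Q\le C$.

Let $\theta_0$ be the center of $Q$. For $\alpha\in\eta\mathbb Z$, put $t_\alpha=t_{\theta_0,\alpha}$ and $v_\alpha=v(t_\alpha)$, and let $x_\alpha=y_*u$ be the point given by Lemma 3.3. Consecutive $x_\alpha$ are at bounded distance, because the corresponding laws $P_w$ have comparable densities.

Let $t=p_\Pi/p_0$ with $\Pi\ne0$ on $Q$. The function $\log(t/t_\alpha)$ is $C\eta$-Lipschitz in $x$. So $\log(t/t_\alpha)(x_\alpha)$ moves from $+\infty$ to $-\infty$ in steps of size at most $C\eta$ as $\alpha$ increases. Choose $\alpha$ for which its absolute value is at most $C\eta$. Then $t$ is an average of functions $t_\alpha e^\lambda$ with
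$$
\lambda(x)=\beta\cdot(x-x_\alpha)+\beta_0,\qquad |\beta|,|\beta_0|\le C\eta .
$$
By concavity of the logarithm,
$$
W(t)\le W(t_\alpha)+\sup_\lambda\Big\{\sqrt n\,\nu_n\frac{(e^\lambda-1)t_\alpha}{1+t_\alpha}-nP_0\frac{(e^\lambda-1)t_\alpha^2}{1+t_\alpha}\Big\}.
$$
By Lemma 3.3, the last term in braces is at most $C\eta nv_\alpha$ in absolute value. For small $\eta$, (3.4) gives $W(t)\le T_\alpha-nv_\alpha/8$, where
$$
T_\alpha=\sqrt n\,|\nu_n\log(1+t_\alpha)|+\sup_\lambda\sqrt n\,\Big|\nu_n\frac{(e^\lambda-1)t_\alpha}{1+t_\alpha}\Big| .
$$
By Lemma 3.3, the functions here and their derivatives in $(\beta,\beta_0)$ have second and fourth moments at most $Cv_\alpha$. Lemma 3.7 gives
$$
\mathbb ET_\alpha^2\le Cnv_\alpha,\qquad \mathbb ET_\alpha^4\le C\big(nv_\alpha+(nv_\alpha)^2\big).
$$
Therefore
$$
\mathbb EW_Q\le\sum_\alpha\mathbb E(T_\alpha-nv_\alpha/8)_+\le C\sum_\alpha\min\{(nv_\alpha)^{1/2},(nv_\alpha)^{-1}\}\le C,
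$$
since $v_\alpha$ grows geometrically in $\alpha$.

*Lower bound.* Let $s_l=s(\theta_l)$ run through the points of $S\cap\mathbb Z^d$ with $\xi(s_l)>1$, and let $N_1$ be their number. The correlations of $\xi$ tend to zero with distance. By Chebyshev's inequality, $N_1\ge cR^d$ with probability tending to one.

Put $t=c_0n^{-1/2}\sum_l\psi_{\theta_l}$ and $m=P_0t$. Then $nm^2$ is negligible, and $(1-m+t)p_0$ is a mixture density. Using $\log(1+f)\ge f-f^2$ for $f\ge-1/2$ and Lemma 3.5, we get
$$
\Lambda_\infty\ge c_0\sum_lZ_n(\theta_l)-nP_nt^2-nm^2\ge\big(c_0-Cc_0^2-o_P(1)\big)N_1 .
$$
A small $c_0$ completes the proof. □

### 3.6. Auxiliary facts

**Lemma 3.7.** *Let $F$ be a smooth random function on a cube $Q\subset\mathbb R^j$ of side at most one, and let $p\ge1$. Then*
$$
\mathbb E\sup_Q|F|^p\le C_{j,p}\max_{|\gamma|\le j}\ \sup_{z\in Q}\mathbb E|\partial^\gamma F(z)|^p .
$$

*Proof.* Apply $\sup_I|f|\le|I|^{-1}\int_I|f|+\int_I|f'|$ in each variable, and then Minkowski's inequality. □

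**Lemma 3.8.** *Let $f(z)=\sum_{l\le2k}c_le^{\beta_l\cdot z}$ with real $c_l$ and $|\beta_l|\le1$. Let $I=[-1/2,1/2]^d$, and let $\mathcal Z\subset I$ be a regular grid of $(2k)^d$ nodes. Then*
$$
\sup_I|f|\le C_{k,d}\min\Big\{\int_I|f|,\ \max_{\mathcal Z}|f|\Big\}.
$$

*Proof.* In each variable, $f$ solves an equation $\prod_{l\le2k}(\partial-\gamma_l)f=0$ with $\gamma\in[-1,1]^{2k}$. By Rolle's theorem, a nonzero solution has fewer than $2k$ real zeros. So in one dimension all three expressions are norms on the solution space. Solutions depend continuously on $\gamma$ and on the initial data. By compactness, the norms are equivalent uniformly in $\gamma$. Apply this to one variable after another. □

The next statement is Theorem 5.11 of van de Geer (2000), combined with Lemmas 7.2 and 7.3 there.

**Lemma 3.9.** *There are absolute constants $c_*,C_*>0$ with the following property. Let $\mathcal P$ be a class of densities within Hellinger distance $\sigma\le4$ of $p_0$, with Hellinger bracketing numbers $N(\delta)$. If*
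$$
\sigma+\int_{c_*\sigma^2}^\sigma\sqrt{\log N(\delta)}\,d\delta\le c_*\sqrt n\,\sigma^2,
$$
*then*
$$
\mathbb P\Big(\sup_{p\in\mathcal P}\nu_n\log\frac{p+p_0}{2p_0}>\frac{\sqrt n\,\sigma^2}{128}\Big)\le C_*e^{-c_*n\sigma^2}.
$$

We also used the following three results.

*Yurinskii's coupling* (Pollard, 2002, Chapter 10). Let $\zeta_i$ be independent centered vectors in $\mathbb R^J$, let $\delta>0$, and put $\epsilon=J\delta^{-3}\sum_i\mathbb E|\zeta_i|^3$. Then $\sum_i\zeta_i$ can be coupled with a centered Gaussian vector of the same covariance so that their distance exceeds $3\delta$ with probability at most $C\epsilon(1+|\log\epsilon|/J)$.

*High maxima* (Piterbarg, 1996, Theorem 7.1). If $E$ is a finite union of unit lattice cubes, then as $\mathfrak z\to\infty$,
$$
\mathbb P\big(\max\nolimits_E\xi>\mathfrak z\big)\sim|E|\,(2\pi)^{-(d+1)/2}\,\mathfrak z^{d-1}e^{-\mathfrak z^2/2}. \tag{3.12}
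$$

*The Chen–Stein theorem* (Arratia, Goldstein and Gordon, 1989, Theorem 2). Suppose that each indicator $I_i$ is independent of the family of indicators outside its neighborhood $\mathcal B_i\ni i$. Then the total variation distance from $(I_i)$ to independent Poisson variables with the same means is at most a constant times
$$
\sum_i\sum_{j\in\mathcal B_i}\mathbb EI_i\,\mathbb EI_j+\sum_i\sum_{j\in\mathcal B_i\setminus\{i\}}\mathbb EI_iI_j .
$$
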